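\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{defin}{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\bk}{\mathbf k}
\newcommand{\ft}{\mathfrak t}
\newcommand{\tg}{\tilde g}
\newcommand{\tu}{\tilde u}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}

\title{Sharp instability results for decelerated cosmological fluids without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Einstein--Euler equations with $p=K\rho$, $0<K<1$, and zero cosmological constant near the flat FLRW solution on $\mathbb T^3$, with no symmetry assumption. We prove that every small perturbation that contains sound (and is irrotational if $K\ge\frac13$) is unstable, and we find the time of the instability, including its constant. The sound separates into plane waves, one for each rational direction, which obey Burgers' equation. Their amplitude keeps its linear size, their gradient grows at the rate of a forming shock, and a Sobolev norm of the fluid rises from $\eps$ to a negative power of $\eps$. No non-degeneracy condition is needed. The same holds for the relativistic Euler equations with $0<K<\frac13$ on the prescribed backgrounds $a(t)=t^\alpha$, $0<\alpha\le\frac2{3(1-K)}$, the critical rate included. We follow the steepening down to polynomially small scales, but do not prove that the gradient becomes infinite.
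\end{abstract}

\section{Introduction}

The spatially flat Friedmann--Lema\^itre--Robertson--Walker (FLRW) solutions with a linear equation of state are the standard description of the early universe, so the fate of their small perturbations is a basic question. They solve the \emph{Einstein--Euler equations}
\begin{equation}\label{EE}
\Ric-\tfrac12Rg=T,\qquad T=(\rho+p)\,u\otimes u+pg,\qquad p=K\rho,\qquad g(u,u)=-1,
\end{equation}
and have the form $-dt^2+a(t)^2dx^2$ with $a\propto t^\alpha$ and $\alpha=\frac2{3(1+K)}$. We take the spatial slices to be a flat torus $\mathbb T^3=\mathbb R^3/\Lambda$ and consider two problems:
\begin{itemize}
\item[(E)] the coupled system \eqref{EE} with $0<K<1$;
\item[(F)] the Euler equations $\nabla_\mu T^{\mu\nu}=0$ on the prescribed metric with $a\propto t^\alpha$, where $0<K<\frac13$ and $0<\alpha\le\alpha_{\rm crit}=\frac2{3(1-K)}$.
\end{itemize}
In conformal time $\eta$, both backgrounds read
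\[
g_{\rm b}=\eta^{2q}(-d\eta^2+dx^2),\qquad \rho_{\rm b}=3q^2\eta^{-3(1+K)q},\qquad u_{\rm b}=\eta^{-q}\pa_\eta,\qquad q=\frac{\alpha}{1-\alpha}.
\]
After rescaling, we pose the data at $\eta=1$. Linear sound waves travel at speed $c$ and have amplitude proportional to $\eta^{-\beta}$, where
\[
c=\sqrt K,\qquad \beta=\tfrac12(1-3K)q .
\]
In (E) we have $q=\frac2{1+3K}$ and $\beta=q-1\in(-\frac12,1)$. In (F) we have $\beta\in(0,1]$, with $\beta=1$ at the critical rate.

Ofner and Oliynyk \cite{OO} recently showed that $\alpha_{\rm crit}$ is sharp, by constructing sequences of plane-symmetric data for (F) that form shocks. Their result leaves open whether the instability belongs to special symmetric solutions or to perturbations in general, and whether it survives the coupling to gravity. We show that it survives, and that it affects every perturbation whose sound component is not negligible.

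\subsection{Prior and related results}

\paragraph{Accelerated and linear expansion.}
That expansion can prevent shocks was first seen in \cite{BRR}. For $0<K<\frac13$, stability is known for the Einstein--Euler system with a positive cosmological constant, beginning with \cite{RS}, and for linear expansion \cite{FOOWlin}. Radiation fluids on prescribed backgrounds form shocks unless the conformal time is finite \cite{Speck}.

\paragraph{Decelerated expansion.}
On prescribed backgrounds the fluid is stable for $\alpha>\alpha_{\rm crit}$ \cite{FOOW}. The instability for $\alpha\le\alpha_{\rm crit}$ was observed numerically in \cite{FMOOW} and proved for particular plane-symmetric data in \cite{OO}. At the critical rate, those data tend to zero in $H^2$ but not in $C^\infty$. For (E), Marshall \cite{Mar} found numerically that small Gowdy-symmetric perturbations form shocks, and Pen and Turok \cite{PT} predicted shocks in the radiation era. Breakdown of some plane-symmetric self-gravitating fluids was proved in \cite{RSt}. In contrast, polytropic equations of state admit stable decelerated solutions \cite{BFW}.

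\paragraph{Nonlinear acoustics.}
Without symmetry, shock formation from small localized data in flat space is proved in \cite{Chr,KWYY}. These works use that the waves leave the interaction region, which they cannot do on a torus. Periodic sound waves are instead studied by resonant averaging \cite{JMR,Sch}. Their decoupling into one Burgers equation for each direction appears in the theory of the incompressible limit \cite{Mas}. We use this structure, together with the normal form method of \cite{Sha}.

\subsection{Main results}

Write $g=\eta^{2q}\tg$, where $\tg=-d\eta^2+dx^2+h$, and define fluid variables $Y_f=(\psi,w)$ by
\begin{equation}\label{fluidvar}
(\rho/\rho_{\rm b})^{\frac K{1+K}}\,\eta^{-q}u_\mu dx^\mu=-(1+c\psi)\,d\eta+w_i\,dx^i .
\end{equation}
The flow is \emph{irrotational} if $\operatorname{curl}w=0$. In (F) the unknown is $Y=Y_f$. In (E) we use the wave gauge \eqref{gauge}, which is available for all data near FLRW, and the unknown is
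\[
Y=(h,P,Q,\psi,w),\qquad P=\eta\pa_\eta h+qh,\qquad Q_i=\eta\pa_ih .
\]

To measure the sound in the data, solve the \emph{linearized} equations \eqref{lin} with data $Y(1)$. For $k\ne0$ in the dual lattice $\Lambda^*$, put $e_k=k/|k|$ and
\[
a^{\rm lin}_k=\lim_{\eta\to\infty}\tfrac12\eta^\beta e^{ic|k|\eta}\big(\hat\psi_k+e_k\cdot\hat w_k\big).
\]
The limit exists by Lemma \ref{modes}. Each primitive $\theta\in\Lambda^*$ carries a plane wave $u^{\rm lin}_\theta$, and we let $\Theta$ be the largest compression among these waves:
\[
u^{\rm lin}_\theta(z)=2\operatorname{Re}\sum_{n\ge1}a^{\rm lin}_{n\theta}e^{in|\theta|z},\qquad \Theta=\max_{\theta,z}\big(-\pa_zu^{\rm lin}_\theta\big).
\]
Thus $\Theta=0$ only if every $a_k^{\rm lin}$ vanishes. For data of size $\eps$, set
\[
\delta(\eta)=\eps\eta^{-\beta},\qquad \ft(\eta)=\int_1^\eta\tau^{-\beta}d\tau,\qquad s(\eta)=(1-K)\,\Theta\,\ft(\eta).
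\]
We say that the solution \emph{breaks} at $T_b$ if it is smooth on $[1,T_b]$ and $T_b$ is the first time at which
\[
\|\nabla Y_f\|_{H^{N-1}}=\delta^{-1}.
\]
For data of size $\eps$ in $H^N$, linear theory predicts the size $\delta$ for this norm.

\begin{theorem}\label{thmE}
Consider {\rm(E)}. There are $\kappa>0$ and $N_0$ such that the following holds for $N\ge N_0$ and all sufficiently small $\eps$. Let $Y$ be a smooth solution, irrotational if $K\ge\frac13$, with
\begin{equation}\label{data}
\|Y(1)\|_{L^2}\le\eps,\qquad \|Y(1)\|_{H^N}\le1 .
\end{equation}
\begin{itemize}
\item[(i)] If $\Theta\ge\eps^{1+\kappa}$, then the solution breaks, and $s(T_b)\le1+\eps^\kappa$. At that time $\delta\le\eps^{1/2}$, and $Y$ is still within $C\delta^{3/4}$ of a constant in $C^1$.
\item[(ii)] Let $\nu>0$. Suppose that $\|Y(1)\|_{H^N}\le\eps$, that $\Theta\ge\nu\eps$, and that $\eps$ is small depending on $\nu$. Then $s(T_b)\ge1-\eps^\mu$, and
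\[
\|\nabla Y\|_{H^{N-1}}\le C\delta(1-s)^{-C}\qquad\text{for }s\le1-\eps^\mu .
\]
For $\frac12\le s\le1-\eps^\mu$ we have, in addition,
\[
\operatorname{osc}Y_f\le C\delta,\qquad \frac{\delta}{C(1-s)}\le\|\nabla Y_f\|_{L^\infty}\le\frac{C\delta}{1-s}.
\]
The constants $\mu,C>0$ depend on $\nu$, but not on $\eps$ or on the data.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thmF}
Theorem \ref{thmE} also holds for {\rm(F)}, including $\alpha=\alpha_{\rm crit}$. Moreover, there is $r>0$ with the following property. If $\|Y(1)\|_{H^N}\le r$, if $w(1)$ is a gradient, and if $Y(1)$ is not constant, then $\|\nabla Y\|_{H^{N-1}}$ exceeds $1$ at some later time.
\end{theorem}

The last theorem describes the solutions that escape the instability. Their fluid part decays faster than any sound wave.

\begin{theorem}\label{thmS}
Consider {\rm(E)} or {\rm(F)} with $0<K<\frac13$, and let $N\ge N_0$ and \eqref{data} hold with $\eps$ small. Assume that the flow is irrotational or that $\beta>\frac12$; in {\rm(E)} the latter means $K<\frac19$. If the solution does not break, then it is future global and converges to a constant state $Y^\infty$, and $\|Y_f-Y_f^\infty\|_{L^2}=O(\eta^{-6\beta/5})$.
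\end{theorem}

\begin{remark}[The hypothesis on $\Theta$]
For a smooth family of data with $Y(1)=\eps\dot Y+O(\eps^2)$, the hypotheses of (ii) hold, after multiplying $\eps$ by a constant, whenever $\Theta(\dot Y)>0$. In (E) this condition is gauge invariant. The comoving density contrast of a linearized solution has Fourier coefficients $\eta^{3/2-q}Z(c|k|\eta)$, where $Z$ is a cylinder function of order $q+\frac12$ \cite{Bar}. It differs from $\frac{1+K}c\hat\psi_k$ by $O(\eta^{-1-\beta})$. So $\Theta(\dot Y)>0$ exactly when the linearized density contrast is not identically zero.

For an example, take a nearly flat metric $\mathring g$ on an umbilic slice with the FLRW mean curvature, let $u$ be the normal, and put $\rho=3q^2+\frac12R(\mathring g)$. These data are irrotational and solve the constraints. They qualify as soon as the linearized scalar curvature is not zero.
\end{remark}

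\begin{remark}[The breaking time]
Under the hypotheses of (ii), and for $\beta<1$,
\[
T_b=(1+o(1))\Big(\frac{1-\beta}{(1-K)\Theta}\Big)^{1/(1-\beta)} .
\]
In proper time this is of order $\eps^{-1/(1-\frac32\alpha(1-K))}$, the power found in \cite{OO}. In (E) it is of order $\eps^{-(1+K)/(2K)}$. At the critical rate, $\log T_b=(1+o(1))/((1-K)\Theta)$ for smooth data, which is the exponential law seen numerically in \cite{FMOOW}.
\end{remark}

\begin{remark}[What is not proved]
Part (ii) gives the exact rate of a forming shock until the gradient has been amplified by $\eps^{-\mu}$. We expect a true singularity soon after $T_b$, but we do not prove this. In that respect the conclusion is weaker than that of \cite{OO}. On the other hand, it applies to arbitrary profiles, including those for which several crossing or degenerate fronts steepen at the same time.
\end{remark}

\subsection{Overview of this article}
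\begin{itemize}
\item Section \ref{sec:not} fixes the notation.
\item Section \ref{sec:eq} writes both problems as a system of balance laws with an entropy, and analyzes the linearized system.
\item Section \ref{sec:est} contains the main estimates. The entropy gives the bound $\|Y\|_{L^2}\lesssim\delta$ without any time integral of the gradient. Until the solution breaks, interpolation then bounds any fixed number of derivatives by almost $\delta$.
\item Section \ref{sec:bur} shows that these bounds suffice to remove all non-resonant interactions. What remains is one Burgers equation for each direction, with a small forcing.
\item Section \ref{sec:pf} proves Theorems \ref{thmE} and \ref{thmF}. The Burgers equations have no smooth solution much beyond $s=1$, so the solution must break by then. Before that time they control the gradient, so it cannot break earlier.
\item Section \ref{sec:S} proves Theorem \ref{thmS}.
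\end{itemize}

\section{Notation and definitions}\label{sec:not}

Greek indices run from $0$ to $3$ and Latin indices from $1$ to $3$. A prime denotes $\pa_\eta$. Integrals over $\mathbb T^3$ use the normalized measure, $\bar f$ is the mean of $f$, and $f^\circ=f-\bar f$. We use the algebra norms
\[
\|f\|_{(m)}=\sum_k(1+|k|)^m|\hat f_k|\lesssim\|f\|_{H^{m+2}},
\]
both for functions and for sequences of Fourier coefficients. Constants may depend on $K,\alpha,N,\Lambda$, and are uniform for nearby lattices.

\begin{defin}[Small losses]
We write $f\preceq g$ if $f\le C\delta^{-C'/N}g$, where $C'$ does not depend on $N$. Estimates involving $\|\cdot\|_{(m)}$ are stated for each fixed $m$, and $C'$ may depend on $m$. Only finitely many of them are used, with $m$ bounded independently of $N$.
\end{defin}

\begin{defin}[Error size]
We put
\[
\kappa=\tfrac\beta{100},\quad\delta_1=\delta\,\eta^{-\beta}\quad\text{if }\beta>0;\qquad\qquad
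\kappa=\tfrac1{100},\quad \delta_1=\delta\,(\eta^{-1/2}+\eps^{1/4})\quad\text{if }\beta\le0 .
\]
Let $\sigma=\min(\kappa,\beta-\frac12)$ if $\beta>\frac12$, and $\sigma=\kappa$ otherwise. We take $N_0$ so large that all the exponents $C'/N$ are at most $\sigma$.
\end{defin}

\begin{defin}[Admissible times]
A time $T$ is \emph{admissible} if $\eps\,\ft(T)\le\eps^{-2\kappa}$. Under the hypotheses of Theorem \ref{thmS}, every $T$ is called admissible.
\end{defin}

If $\beta\le0$ and $T$ is admissible, then $T^{1-\beta}\lesssim\eps^{-1.02}$ and $-\beta/(1-\beta)<\frac13$. So in all cases we have, on $[1,T]$,
\begin{equation}\label{elem}
\delta\lesssim\eps^{0.66},\qquad \delta^2+\delta/\eta\lesssim\delta_1\lesssim\delta,\qquad \eta\le\delta^{-C'},\qquad \int_1^T\delta^{3/4}\,\frac{d\eta}\eta\lesssim\eps^{1/3}.
\end{equation}
Furthermore,
\begin{equation}\label{int}
\int_1^T\delta_1\delta^{-\sigma}d\eta\le\eps^{4\kappa}\qquad\text{if }\eps\,\ft(T)\le\eps^{-2\kappa}\text{ or if }\beta>\tfrac12 .
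\end{equation}
In the first case, splitting the integral at $\eta=\eps^{-1/2}$ gives the bound $C\eps^{22\kappa}$. In the second, the integrand is $\eps^{1-\sigma}\eta^{-2\beta+\beta\sigma}$, which is integrable.

\section{The Einstein--Euler equations in wave gauge}\label{sec:eq}

We treat (E). Problem (F) is obtained by deleting $h$, $P$, $Q$ and their equations.

\subsection{The equations of motion}

Let $L=\log(\rho/\rho_{\rm b})$ and $\tu=\eta^qu$. By \eqref{fluidvar}, these are smooth functions of $(h,Y_f)$. With indices moved by $\tg$, the Euler equations are
\begin{equation}\label{euler}
\tu(L)+(1+K)\tilde\nabla_\mu\tu^\mu=0,\qquad
\tu^\mu\tilde\nabla_\mu\tu_\nu+(\delta^\mu_\nu+\tu^\mu\tu_\nu)\Big(\frac{K\,\pa_\mu L}{1+K}+\frac{2\beta}\eta\delta^0_\mu\Big)=0 .
\end{equation}
With $\phi=q\log\eta$, Einstein's equations are
\[
\Ric(\tg)-2\tilde\nabla^2\phi+2d\phi\otimes d\phi-(\tilde\Box\phi+2|d\phi|_{\tg}^2)\tg
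=\frac{3q^2e^L}{\eta^2}\Big((1+K)\tu\otimes\tu+\frac{1-K}2\tg\Big).
\]
We impose the gauge condition
\begin{equation}\label{gauge}
\tilde\Gamma_\mu:=\tg_{\mu\lambda}\tg^{\nu\tau}\tilde\Gamma^\lambda_{\nu\tau}=\frac{2q}\eta\,h_{0\mu}.
\end{equation}
Gauges of this kind are used in \cite{Rin,RS}; see \cite{RK} for a related choice in linear theory. Substitute \eqref{gauge} into $\tilde\Box\phi$ and into
\[
\Ric(\tg)_{\mu\nu}=-\tfrac12\tg^{\lambda\tau}\pa_\lambda\pa_\tau h_{\mu\nu}+\pa_{(\mu}\tilde\Gamma_{\nu)}+O(|\pa h|^2).
\]
This expresses $\eta^2\tg^{\lambda\tau}\pa_\lambda\pa_\tau h$ as a smooth function of $Y$. The linear terms $\pa_{(\mu}h_{\nu)0}$ coming from $\pa_{(\mu}\tilde\Gamma_{\nu)}$ and from $\tilde\nabla^2\phi$ cancel. With $D=\eta\pa_\eta$, the linearized equation is
\begin{equation}\label{wave}
\begin{gathered}
\big(D^2+(2q-1)D-\eta^2\Delta\big)h=\mathcal S,\qquad \mathcal S_{00}=6qL-(4q^2+2q)h_{00},\\
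\mathcal S_{0i}=2qh_{0i}-4q(q+1)w_i,\qquad \mathcal S_{ij}=2q\big(h_{00}+(2q-1)L\big)\delta_{ij}.
\end{gathered}
\end{equation}
To this order, $L=\frac{1+K}K(c\psi+\frac12h_{00})$.

In first order form, the exact metric equations are
\begin{equation}\label{metric}
h'=\frac{P-qh}\eta,\qquad Q'-\nabla P=-\frac\beta\eta Q,\qquad
-\tg^{00}P'-2\tg^{0i}\pa_iP-\tg^{ij}\pa_iQ_j=\frac{\mathcal B(Y)}\eta ,
\end{equation}
with $\mathcal B$ smooth. They propagate the identity $Q=\eta\nabla h$. Hence every first derivative of $h$ is $\eta^{-1}$ times a linear function of $Y$. The linearized system consists of the first two equations in \eqref{metric} and
\begin{equation}\label{lin}
P'-\dv Q=\frac{-\beta P+\beta qh+\mathcal S}\eta,\qquad \psi'+c\dv w=\frac{\mathcal S_\psi}\eta,\qquad w'+c\nabla\psi=-\frac{2\beta}\eta w,
\end{equation}
where $\mathcal S_\psi=c(Q_i)_{0i}-\frac c2(P-qh)_{ii}-\frac1{2c}(P-qh)_{00}$. We abbreviate it as
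\[
Y'+A^j\pa_jY=\eta^{-1}BY .
\]
The matrices $A^j$ are symmetric.

Given data that solve the constraints, set $h_{0\mu}=0$ at $\eta=1$ and determine $h_{0\mu}'$ from \eqref{gauge}. By the usual argument with the Bianchi identity, the solution of \eqref{euler} and \eqref{metric} then satisfies \eqref{gauge} and \eqref{EE} for as long as it exists; see \cite{Rin,RS}.

The two-form $d(\rho^{K/(1+K)}u_\mu dx^\mu)$ is closed, and the Euler equations say that its contraction with $u$ vanishes. It is therefore transported by the flow. Its spatial part is a constant multiple of $\omega=\eta^{2\beta}dw$, so
\begin{equation}\label{vort}
\omega'+\mathcal L_v\omega=0,\qquad v^i=u^i/u^0=w_i-h_{0i}+O(|Y|^2),
\end{equation}
where $\mathcal L$ is the Lie derivative on $\mathbb T^3$.

\subsection{Conservation form and entropy}

\begin{lem}\label{structure}
Near $Y=0$ there are variables $U=Y+O(|Y|^2)$, which differ from $Y$ only in the fluid part $U_f=U_f(h,Y_f)$, with the following properties.
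\begin{itemize}
\item[(a)] We have
\[
U'+A^j\pa_jU-\eta^{-1}BU=\mathcal N:=-\pa_j\mathcal F^j(U)+\eta^{-1}\mathcal R(U).
\]
Here $\mathcal F^j$ and $\mathcal R$ are smooth and vanish to second order at $0$. The fluid components of $\mathcal F^j$ depend only on $(h,U_f)$.
\item[(b)] There is a smooth function $\mathcal H(U)=|U|^2+O(|U|^3)$ such that
\[
\frac d{d\eta}\int\mathcal H(U)=\frac1\eta\int\big(2\langle BU,U\rangle+O(|U|^3)\big).
\]
\item[(c)] The system is symmetrizable hyperbolic. Its principal part and its symmetrizer $H$ are block diagonal, and $H(0)=\Id$. The metric blocks depend only on $h$, and the fluid blocks only on $(h,U_f)$.
\end{itemize}
\end{lem}

\begin{proof}
Freeze $h$ and discard the terms with a factor $\eta^{-1}$. The equations for $(P,Q)$ become a linear system of conservation laws, with conserved density $-\tg^{00}|P|^2+\tg^{ij}Q_i\cdot Q_j$.

The fluid equations become the Euler equations in a constant metric. The densities of particle number and momentum,
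\[
V_0=e^{L/(1+K)}\tu^0,\qquad V_i=(1+K)e^L\tu^0\tu_i,
\]
are conserved, and they are local coordinates for the fluid state. For each $h$, let $U_f$ be the affine function of $V$ that agrees with $Y_f$ to first order at $Y_f=0$. The energy density is conserved as well. Subtract its affine approximation in $U_f$ at $0$, and subtract the corresponding terms from its flux. This gives an entropy and an entropy flux that vanish to second order at $U_f=0$ (see \cite[Ch.~5]{Daf}). For $h=0$, the energy density is $V_0^{1+K}+\sum_iV_i^2/(2+2K)$ up to cubic terms. To first order, $V_0=1+\psi/c$ and $V_i=(1+K)w_i$. So the entropy is $\frac{1+K}2|U_f|^2+O(|U_f|^3)$.

Let $\mathcal H$ be the sum of $|h|^2$, the density for $(P,Q)$, and $\frac2{1+K}$ times the entropy. Half the Hessians of the three summands in their own variables form the symmetrizer.

When $h$ is unfrozen, the additional terms contain a factor $\pa h=O(|U|/\eta)$. In the conservation laws this factor multiplies a quantity of size $O(|U|)$, and in the entropy identity one of size $O(|U|^2)$. This proves (a)--(c).
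\end{proof}

By (c) and the standard theory \cite[Ch.~2]{Maj}, smooth data have a unique smooth solution. It continues for as long as $\|Y\|_{L^\infty}$ stays small and $\|Y\|_{H^N}$ stays bounded.

If $\beta\le0$, the flow is irrotational, and we adopt the following convention. Let $\mathbb P$ be the projection onto the divergence-free, mean-free part of the $w$ component. On the nonzero modes we replace $B$ by $B-\mathbb P$. Since $\mathbb PY=0$, this adds $\eta^{-1}\mathbb P(U-Y)$ to $\mathcal N$. That term obeys the same Sobolev bounds as $\eta^{-1}\mathcal R(U)$, and we include it there. Irrotational linear solutions are not affected.

\subsection{The linearized system}

Let $\Phi_k(\eta,\tau)$ be the propagator of $y'=(-iA(k)+B/\eta)y$, where $A(k)=k_jA^j$. The eigenvalue $c$ of $A(e_k)$ is simple. Its right and left eigenvectors have only fluid components, namely $r_k=(1,e_k)$ and $l_k=\frac12(1,e_k)$.

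\begin{lem}\label{modes}
The following holds uniformly for $|k|,|k'|\gtrsim1$ and $\eta\ge\tau\ge1$.
\begin{itemize}
\item[(a)] There are Hermitian matrices $G=G(\eta k)\simeq\Id$ with $|G-\Id|\lesssim(\eta|k|)^{-1}$ such that
\[
\langle Gy,y\rangle'\le-2\beta\eta^{-1}\langle Gy,y\rangle
\]
for every solution $y$. In particular, $|\Phi_k(\eta,\tau)|\lesssim(\tau/\eta)^\beta$.
\item[(b)] The limit $\ell_k(\tau)=\lim_{\eta\to\infty}\eta^\beta e^{ic|k|\eta}l_k\Phi_k(\eta,\tau)$ exists, and
\[
\ell_k(\tau)=\t{}\tau^\beta e^{ic|k|\tau}\big(l_k+O(\tau^{-1})\big),\qquad |\ell_k(1)-\ell_{k'}(1)|\lesssim|k-k'|^{1/2}.
\]
\end{itemize}
\end{lem}

\begin{proof}
(a) The eigenvalues $\lambda_j$ of $A(e_k)$ are $0,\pm c,\pm1$. Let $\Pi_j$ be the spectral projections. We read off $\operatorname{Re}\langle By,y\rangle$ on each eigenspace from \eqref{metric} and \eqref{lin}.
\begin{itemize}
\item For $\pm1$, only $P$ and $Q=\mp e_kP$ are nonzero, and the value is $-\beta|y|^2$.
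\item For $\pm c$, only $\psi$ and $w=\pm e_k\psi$ are nonzero, and the value is $-2\beta|w|^2=-\beta|y|^2$.
\item For $0$, only $h$ and the parts of $Q$ and $w$ orthogonal to $k$ are nonzero. The value is $-q|h|^2-\beta|Q|^2-2\beta|w|^2$, with a further $-|w|^2$ if $\beta\le0$. This is at most $-\beta|y|^2$.
\end{itemize}
Put $z=\eta k$ and
\[
M=\sum_{j\ne l}\frac{i\,\Pi_j(B+B^*)\Pi_l}{\lambda_j-\lambda_l},\qquad G_1=\Id+\chi(|z|)\frac M{|z|}.
\]
Here $\chi$ is a cutoff to large $|z|$, chosen so that $G_1\ge\frac12$. The quantity $\eta\langle G_1y,y\rangle'$ is the quadratic form of
\[
z\cdot\nabla G_1+G_1B+B^*G_1+i[A(z),G_1]=\sum_j\Pi_j(B+B^*)\Pi_j+O(|z|^{-1})\le\Big(-2\beta+\frac C{|z|}\Big)G_1 .
\]
So $G=e^{C/|z|}G_1$ has the stated properties.

(b) Since $l_k(B+\beta)r_k=0$, there is a bounded row vector $m_k$ with
\[
l_k(B+\beta)+im_k\big(c-A(e_k)\big)=0 .
\]
For every solution $y$, the derivative of $\eta^\beta e^{ic|k|\eta}\big(l_k+m_k/(\eta|k|)\big)y$ is then $O(\eta^{\beta-2}|y|)$. By (a) this is integrable, which gives the limit and the first formula. It follows that
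\[
\ell_k(1)=\ell_k(\eta)\Phi_k(\eta,1)=\eta^\beta e^{ic|k|\eta}l_k\Phi_k(\eta,1)+O(\eta^{-1}).
\]
By Duhamel's formula and (a), the main term changes by $O(\eta|k-k'|)$ when $k$ is replaced by $k'$. Take $\eta=|k-k'|^{-1/2}$ if this exceeds $1$. Otherwise the claim follows from the boundedness of $\ell_k(1)$.
\end{proof}

Let $\mathcal E$ be the linear space of constant states that describe the background in another normalization. In (E), it consists of the states with $h_{ij}$ constant, $P=qh$, and all other components zero. In (F), it consists of the states $(\psi,0)$. The matrix $B$ has growing modes in (E), but the gauge condition excludes them.

\begin{lem}\label{zero}
For a small solution, $\bar U'=\eta^{-1}\big(B_0\bar U+O(\|U\|_{L^2}^2)\big)$. The matrix $B_0$ vanishes on $\mathcal E$. On an invariant complement of $\mathcal E$, it satisfies $|\eta^{B_0}|\lesssim\eta^{-2\beta}$ if $\beta>0$, and $|\eta^{B_0}|\lesssim\eta^{-1-2\beta}$ if $\beta\le0$.
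\end{lem}

\begin{proof}
By Lemma \ref{structure}(a), the equation holds with $B$ in place of $B_0$. In (F) this suffices.

In (E), let $\mathsf C$ be the linear map consisting of $Q$ and the linearization of $\eta\tilde\Gamma_\mu-2qh_{0\mu}$. Then $\mathsf C\bar U=O(\|U\|_{L^2}^2)$, so we may take $B_0=B+F\mathsf C$ for any matrix $F$. Let $\mathcal V=\bigcap_j\ker\mathsf CB^j$. By the pole placement theorem \cite[Chs.~2--3]{Won}, we can choose $F$ so that the map induced by $B_0$ on the quotient by $\mathcal V$ has its spectrum in $(-\infty,-10]$.

On $\mathcal V$ we have $B_0=B$. The orbits there are the homogeneous solutions of \eqref{wave} and \eqref{lin} that satisfy the linearized gauge condition
\[
Dh_{0i}=-2qh_{0i},\qquad D(h_{00}+h_{ii})=-4qh_{00}.
\]
The first relation gives $h_{0i}\propto\eta^{-2q}$, and then \eqref{wave} gives $w=0$. The trace-free part of $h_{ij}$ is a combination of $1$ and $\eta^{1-2q}$.

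For the scalar part, add the $00$ equation in \eqref{wave} to the spatial trace and use the second relation. This gives $Dh_{00}+qh_{00}=-3qL$. The continuity equation reads $3qDL=-(q+1)Dh_{ii}$. Together they give
\[
\big(D^2+(2q+1)D+4q(q+1)\big)h_{00}=0 .
\]
The roots are not real, and their real part is $-q-\frac12$. So every orbit converges to a point of $\mathcal E$ at the rate $\eta^{1-2q}+\eta^{-q-1/2}$. Since $q=1+\beta$, the claim follows.
\end{proof}

\section{Preliminary estimates}\label{sec:est}

\subsection{Energy estimates}

We correct the energy by the Fourier multiplier $G-\Id$. This extends the correction used in \cite{FOOW} to the coupled system.

\begin{lem}\label{energy}
Suppose that $\|U\|_{W^{1,\infty}}$ is small.
\begin{itemize}
\item[(a)] There is a functional $E=\langle GU^\circ,U^\circ\rangle_{L^2}+O(\|U\|_{L^\infty}\|U\|^2_{L^2})$ such that
\[
E'\le-2\beta\eta^{-1}E+C\eta^{-1}\|U\|_{L^\infty}\|U\|_{L^2}^2 .
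\]
\item[(b)] We have
\[
\|\nabla Y(\eta)\|_{H^{N-1}}\lesssim\eta^{-\beta}\|\nabla Y(1)\|_{H^{N-1}}\exp\Big(C\int_1^\eta\big(\|\nabla Y_f\|_{L^\infty}+\tau^{-1}\|Y\|_{W^{1,\infty}}\big)d\tau\Big).
\]
\item[(c)] With a constant $C_1$ independent of $N$,
\[
\|\nabla Y(\eta)\|_{H^{N-1}}\lesssim\eta^{C_1}\Big(\|\nabla Y(1)\|_{H^{N-1}}+\sup_{[1,\eta]}\|\nabla Y_f\|_{H^{N-1}}\Big).
\]
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $E=\int\mathcal H(U)-|\bar U|^2+\langle(G-\Id)U^\circ,U^\circ\rangle_{L^2}$. By Lemma \ref{structure}, the derivative of the first two terms is $2\eta^{-1}\langle BU^\circ,U^\circ\rangle_{L^2}$, up to the stated error. Since $|k||G-\Id|\lesssim\eta^{-1}$, the contribution of $\mathcal N$ to the derivative of the last term is at most
\[
C\eta^{-1}\|U\|_{L^2}\big(\|\mathcal F\|_{L^2}+\|\mathcal R\|_{L^2}\big)\lesssim\eta^{-1}\|U\|_{L^\infty}\|U\|_{L^2}^2 .
\]
The remaining terms add up to the derivative of $\langle GU^\circ,U^\circ\rangle_{L^2}$ along the linear flow. Now apply Lemma \ref{modes}(a).

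(b) Sum $\langle(H(U)+G-\Id)W,W\rangle_{L^2}$ over all $W=\pa^IU$ with $1\le|I|\le N$. The linear terms and the multiplier are treated as in (a). By Lemma \ref{structure}(c) and Moser's inequalities, the commutators are bounded in $L^2$ by a constant times
\[
\big(\|\nabla U_f\|_{L^\infty}+\|\nabla h\|_{L^\infty}\big)\|\nabla U\|_{H^{N-1}}+\|\nabla h\|_{H^{N-1}}\|\nabla U\|_{L^\infty}.
\]
The first derivatives of the coefficients are $O(|\nabla U_f|+|U|/\eta)$. Since $\nabla h=Q/\eta$ and $\bar Q=0$, all error terms are bounded by $\|\nabla U\|_{H^{N-1}}^2$ times the integrand in (b). Gr\"onwall's inequality gives the claim.

(c) Apply the same computation to \eqref{metric} alone, without the multiplier. The derivative of the metric energy is at most
\[
\eta^{-1}\big(2|B|+C\|Y\|_{W^{1,\infty}}\big)\|\nabla Y\|_{H^{N-1}}^2 .
\]
Only $C$ depends on $N$, and it multiplies a small quantity.
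\end{proof}

\subsection{Decay up to the breaking time}

From now on we assume \eqref{data}. By \eqref{elem}, we can fix $J$, independent of $N$, such that $\eta^{C_1}\delta^{-2}\le\delta^{1-J}$ at admissible times. Let $T_*$ be the supremum of the times up to which the solution is smooth and
\begin{equation}\label{boot}
\|Y\|_{L^\infty}<r_0,\qquad \|\nabla Y\|_{H^{N-1}}<\delta^{-J},\qquad \|\nabla Y_f\|_{H^{N-1}}<\delta^{-1}.
\end{equation}
Here $r_0$ is a small constant.

The solution drifts along $\mathcal E$, and we remove this drift by a symmetry. In (E), the equations and the gauge are invariant under linear changes of $x$, which deform the lattice. In (F), the equations are invariant under multiplication of $\rho$ by a constant. Both symmetries act affinely on $Y$ and preserve $\mathcal E$. We say that the solution is \emph{normalized at $T$} if $\bar h_{ij}(T)=0$ in (E), or if $\bar\psi(T)=0$ in (F). In (E) we achieve this by the change $x\mapsto\gamma^{1/2}x$, where $\gamma_{ij}$ is the mean of $\tg_{ij}(T)$.

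\begin{lem}\label{decay}
Let $T<T_*$ be admissible, and normalize the solution at $T$. The normalizing transformation is $O(\eps)$-close to the identity, and on $[1,T]$
\begin{equation}\label{low}
\|Y\|_{L^2}\lesssim\delta,\qquad \|Y\|_{W^{1,\infty}}\le\delta^{3/4},\qquad \|Y\|_{H^m}\preceq\delta,\qquad |\bar U|\preceq\delta_1 .
\end{equation}
If $T_*$ is finite and admissible, then the solution breaks at $T_*$.
\end{lem}

\begin{proof}
Let $X(T)=\sup_{[1,T]}\|Y\|_{L^2}/\delta$, where $Y$ is normalized at $T$. This function is continuous, and $X(1)\lesssim1$. So it suffices to show that $X(T)\le\eps^{-1/100}$ implies $X(T)\lesssim1$.

Under this assumption $\|Y\|_{L^2}\le\delta^{0.98}$. Interpolation with \eqref{boot} gives $\|Y\|_{W^{1,\infty}}\le\delta^{3/4}$ for large $N$. The normalized data are within $C\eps$ of $\mathcal E$ in $L^2$. Lemma \ref{energy}(a) and \eqref{elem} therefore give
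\[
\eta^{2\beta}\|U^\circ\|_{L^2}^2\lesssim\eps^2+\eps^{1/3}X^2\eps^2\lesssim\eps^2 .
\]

Split $\bar U=U_n+U_d$, where $U_n\in\mathcal E$ and $U_d$ lies in the complement from Lemma \ref{zero}. We have $|U_d(1)|\lesssim\eps$. The normalization gives $|U_n(T)|\lesssim|U_d(T)|+\|U(T)\|_{L^2}^2$. We integrate the equation for $U_d$ forward from $1$, and that for $U_n$ backward from $T$. The source is $O(X^2\delta^2/\eta)$. If $\beta>0$, the result is
\[
|\bar U|\lesssim\eps\eta^{-2\beta}(1+\log\eta).
\]
If $\beta\le0$, it is
\[
|\bar U|\lesssim\eps\eta^{-1-2\beta}+X^2\delta(T)^2(1+\log T)\lesssim\eps\eta^{-1-2\beta}+\eps^{5/4}\lesssim\delta_1 .
\]
In both cases $|\bar U|\lesssim\delta$ and $|\bar U|\preceq\delta_1$. Hence $X(T)\lesssim1$, and interpolation gives the third bound in \eqref{low}. At $\eta=1$, both the original and the normalized solution are $O(\eps)$ in $L^2$. So the transformation is $O(\eps)$-close to the identity.

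It follows that the first inequality in \eqref{boot} holds with room to spare. So does the second, because Lemma \ref{energy}(c) gives $\|\nabla Y\|_{H^{N-1}}\lesssim\eta^{C_1}\delta^{-2}\le\delta^{1-J}$. If $T_*$ is finite and admissible, the solution therefore continues past $T_*$, and the third inequality becomes an equality there.
\end{proof}

\subsection{The non-acoustic part}

\begin{lem}\label{nonac}
In the setting of Lemma \ref{decay}, we have $\|h\|_{(m)}+\|\mathbb PU\|_{(m)}\preceq\delta_1$.
\end{lem}

\begin{proof}
The bound for $h$ follows from \eqref{low} and $\nabla h=Q/\eta$. Since $\|U-Y\|_{(m)}\preceq\delta^2$ and $dw=\eta^{-2\beta}\omega$, it remains to show that $\|\omega\|_{(m)}\preceq\eps$ when $\omega\not\equiv0$. In that case $\beta>0$, and \eqref{int} holds.

Initially $\|\omega\|_{L^2}\lesssim\eps^{1-1/N}$. Suppose that $\|\omega\|_{L^2}\le\eps^{1-2/N}$ up to some time. Interpolation with \eqref{boot} then gives $\|\omega\|_{(m)}\preceq\eps$, and hence $\|\mathbb PY\|_{(m)}\preceq\delta_1$.

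Let $\xi=c^{-1}\nabla\Delta^{-1}\psi^\circ$. The fluid equations give $\|\psi'+c\dv w\|_{(m)}\preceq\delta_1$. Together with \eqref{vort} and \eqref{low}, this shows that $v=-\xi'+v_1$ with $\|v_1\|_{(m)}\preceq\delta_1$. Now \eqref{vort} becomes
\[
(\omega-\mathcal L_\xi\omega)'=-\mathcal L_{v_1}\omega+\mathcal L_\xi\mathcal L_v\omega .
\]
The right side is $\preceq\eps\delta_1$ in $L^2$, and $\|\mathcal L_\xi\omega\|_{L^2}\preceq\eps\delta$. By \eqref{int}, $\|\omega(\eta)-\omega(1)\|_{L^2}\le\eps$. This improves the assumed bound, which therefore holds on all of $[1,T]$.
\end{proof}

\section{Derivation of a Burgers-type equation}\label{sec:bur}

\begin{prop}\label{burgers}
In the setting of Lemma \ref{decay}, there are smooth real functions $u_\theta(\eta,z)$, one for each primitive $\theta\in\Lambda^*$, with period $2\pi/|\theta|$ and mean zero in $z$, such that
\begin{gather}
Y_f=\eta^{-\beta}\sum_\theta u_\theta(\eta,e_\theta\cdot x-c\eta)\,r_\theta+Z,\qquad \|Z\|_{C^1}\preceq\delta_1,\label{rep}\\
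u_\theta'+(1-K)\eta^{-\beta}u_\theta\pa_zu_\theta=f_\theta,\qquad \sum_\theta\|f_\theta\|_{C^1}\preceq\eps\delta_1 .\label{B}
\end{gather}
Their Fourier coefficients $b$ satisfy $\|b\|_{(m)}\preceq\eps$. At the initial time,
\begin{equation}\label{init}
\Big|\max_{\theta,z}\big(-\pa_zu_\theta(1,z)\big)-\Theta\Big|\le\eps^{1+3\kappa},\qquad
\sum_\theta\|u_\theta(1)\|_{C^1}\lesssim\eps+\|\nabla Y(1)\|_{H^2}.
\end{equation}
Here $\Theta$ refers to the original data.
\end{prop}

\begin{proof}
\textbf{Amplitudes.} Put $a_k(\eta)=\ell_k(\eta)\hat U_k(\eta)$. Since $\ell_k(\eta)\Phi_k(\eta,\tau)=\ell_k(\tau)$, we have exactly
\[
a_k'=\ell_k\hat{\mathcal N}_k .
\]
Hence $\|a\|_{(m)}\preceq\eps$ and $\|a'\|_{(m)}\preceq\eps\delta$.

We label the sound modes by pairs $\bk=(k,\lambda)$ with $k\ne0$ and $\lambda=\pm|k|$. Set $a_{(k,|k|)}=a_k$, $a_{-\bk}=\overline{a_{\bk}}$ and $r_{\bk}=(1,k/\lambda)$. Lemma \ref{modes}(b), Lemma \ref{nonac} and the bound for $\bar U$ give
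\[
\|U_f-U^s\|_{(m)}\preceq\delta_1,\qquad\text{where}\quad U^s=\eta^{-\beta}\sum_{\bk}a_{\bk}e^{i(k\cdot x-c\lambda\eta)}r_{\bk}.
\]

In the formula for $a_k'$ we make three replacements. We replace $\ell_k$ by its leading term, $\mathcal N$ by the quadratic part of $-\pa_j\mathcal F^j$, and $(h,U_f)$ by $(0,U^s)$. By Lemma \ref{structure}(a), the errors are $\preceq\eta^\beta(\delta^2/\eta+\delta^3+\delta\delta_1)\lesssim\eps\delta_1$. Thus
\begin{equation}\label{amp}
a_{\bk}'=\eta^{-\beta}\sum_{k_1+k_2=k}C^{\bk}_{\bk_1\bk_2}\,a_{\bk_1}a_{\bk_2}\,e^{ic\Omega\eta}+g_{\bk},\qquad \Omega=\lambda-\lambda_1-\lambda_2,
\end{equation}
where $|C^{\bk}_{\bk_1\bk_2}|\lesssim|k|$ and $\|g\|_{(m)}\preceq\eps\delta_1$.

\textbf{Resonances.} If $\Omega=0$, then $\bk_1$, $\bk_2$ and their sum $\bk$ are null vectors. They are therefore integer multiples of one vector $(\theta,|\theta|)$ with $\theta$ primitive. If $\Omega\ne0$, then
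\begin{equation}\label{div}
|\Omega|\gtrsim(|k_1|+|k_2|)^{-3}.
\end{equation}
Indeed, if $k_1$ and $k_2$ are parallel, then $\Omega$ is a nonzero integer multiple of the length of a lattice vector. If they are not, Heron's formula gives
\[
\prod_{\pm,\pm}\big||k|\pm|k_1|\pm|k_2|\big|=4|k_1\times k_2|^2\gtrsim1,
\]
and each factor is $O(|k_1|+|k_2|)$. The bound is uniform under small deformations of the lattice.

For a resonant triple with $\bk=n(\theta,|\theta|)$, the coefficient is
\[
C^{\bk}_{\bk_1\bk_2}=-\tfrac i2\,n|\theta|\;(e_\theta)_j\,l_\theta\,\pa_U^2\mathcal F^j(0)(r_\theta,r_\theta).
\]
By first order perturbation theory, the last factor is the derivative along $r_\theta$ of the characteristic speed in the direction $e_\theta$. For a fluid with velocity $ve_\theta$ this speed is $(v+c)/(1+cv)$, so the factor equals $1-K$.

\textbf{Normal form.} Define
\[
b_{\bk}=a_{\bk}-\eta^{-\beta}\sum_{k_1+k_2=k,\ \Omega\ne0}\frac{C^{\bk}_{\bk_1\bk_2}}{ic\Omega}\,a_{\bk_1}a_{\bk_2}\,e^{ic\Omega\eta}.
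\]
By \eqref{div}, $\|b-a\|_{(m)}\lesssim\eta^{-\beta}\|a\|_{(m+4)}^2\preceq\eps\delta$. When we differentiate $b$, the derivative of the exponential cancels the non-resonant terms in \eqref{amp}. The derivatives of $\eta^{-\beta}$ and of $a$ contribute $\preceq\eps\delta/\eta+\eps\delta^2$. Replacing $a$ by $b$ in the resonant terms costs $\preceq\eps\delta^2$.

Now put
\[
u_\theta=\sum_{n\ne0}b_{n(\theta,|\theta|)}e^{in|\theta|z}.
\]
Each $\bk$ belongs to exactly one $\theta$. So the sum over $\theta$ of the $C^1$ norms is bounded by the norm $\|\cdot\|_{(1)}$ of the coefficients. This proves \eqref{rep} and \eqref{B}.

\textbf{Initial values.} At $\eta=1$, replacing $b$ by $a$ and $U$ by $Y$ changes the coefficients by $\preceq\eps^2$ in $\|\cdot\|_{(1)}$. The normalization changes each $k\ne0$ and each $\hat Y_k(1)$ by a relative amount $O(\eps)$. By Lemma \ref{modes}(b), it changes the sequence $|k|a_k$ by at most $C\eps^{1/2}\|Y(1)\|_{(2)}\preceq\eps^{3/2}$ in $\ell^1$. Since $|a_k^{\rm lin}|\lesssim|\hat Y_k(1)|$, both statements in \eqref{init} follow.
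\end{proof}

Along the characteristics $z'=(1-K)\eta^{-\beta}u_\theta$ of \eqref{B}, the compression $\zeta=-\pa_zu_\theta$ satisfies the Riccati equation
\begin{equation}\label{ric}
\zeta'=(1-K)\eta^{-\beta}\zeta^2-\pa_zf_\theta .
\end{equation}

\section{Proof of Theorems \ref{thmE} and \ref{thmF}}\label{sec:pf}

The proof treats (E) and (F) together. Let $T<T_*$ satisfy $\eps\,\ft(T)\le\eps^{-2\kappa}$, and normalize the solution at $T$. By \eqref{B} and \eqref{int}, the numbers $d_\theta=\int_1^T\|f_\theta\|_{C^1}d\eta$ satisfy
\begin{equation}\label{forcing}
\sum_\theta d_\theta\le\eps^{1+3\kappa}.
\end{equation}
Put $\Theta_\pm=\Theta\pm2\eps^{1+3\kappa}$. If $\Theta\ge\eps^{1+\kappa}$, then $|\Theta_\pm/\Theta-1|\le2\eps^{2\kappa}$.

\begin{proof}[Proof of part (i)]
Follow the characteristic that starts at the point of largest compression. By \eqref{init}, \eqref{forcing} and Lemma \ref{ode}(a), we have $(1-K)\Theta_-\ft(T)<1$, and along this characteristic
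\begin{equation}\label{lower}
\zeta\ge\frac{\Theta_-}{1-(1-K)\Theta_-\ft}.
\end{equation}
Define $T_1$ by $s(T_1)=1+\eps^\kappa$. It is finite because $\beta\le1$. It satisfies $\eps\,\ft(T_1)\le\eps^{-2\kappa}$ and $(1-K)\Theta_-\ft(T_1)>1$. So we cannot take $T=T_1$, which means that $T_*\le T_1$. By Lemma \ref{decay}, the solution breaks at $T_b=T_*$. The remaining claims follow from \eqref{elem} and \eqref{low}.
\end{proof}

\begin{proof}[Proof of part (ii)]
Let $0<\mu\le\kappa$, and let $T<T_*$ satisfy $s(T)\le1-\eps^\mu$. Then $\eps\,\ft(T)\lesssim\nu^{-1}$, so the estimates above apply. On $[1,T]$ we have $1-(1-K)\Theta_+\ft\ge\frac12(1-s)$.

Apply Lemma \ref{ode}(b) along every characteristic of every $u_\theta$. With \eqref{init} and \eqref{forcing}, this gives
\[
\sum_\theta\|\pa_zu_\theta\|_{L^\infty}\le\frac2{1-s}\sum_\theta\big(\|\pa_zu_\theta(1)\|_{L^\infty}+d_\theta\big)\lesssim\frac\eps{1-s}.
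\]
Integrating \eqref{B} itself along characteristics gives $\sum_\theta\|u_\theta\|_{L^\infty}\lesssim\eps$. By \eqref{rep},
\begin{equation}\label{upper}
\|Y_f\|_{L^\infty}\lesssim\delta+\delta_1\delta^{-\sigma},\qquad \|\nabla Y_f\|_{L^\infty}\lesssim\frac\delta{1-s}+\delta_1\delta^{-\sigma}.
\end{equation}
We have $\delta\,d\eta=\eps\,ds/((1-K)\Theta)$ and $\Theta\ge\nu\eps$. So \eqref{int} yields
\[
\int_1^\eta\|\nabla Y_f\|_{L^\infty}d\tau\lesssim1+\nu^{-1}\log\frac1{1-s}.
\]
Lemma \ref{energy}(b), \eqref{low} and \eqref{elem} now give
\[
\|\nabla Y\|_{H^{N-1}}\le C\delta(1-s)^{-C/\nu},
\]
with $C$ independent of $\mu$. Choose $\mu\le\nu/(2C)$. Then the right side is at most $C\delta\eps^{-1/2}$, which is much smaller than $\delta^{-1}$. Hence the solution does not break while $s\le1-\eps^\mu$.

Finally, let $s\ge\frac12$. Since $\Theta\lesssim\eps$ and $\ft\le\eta^{3/2}$, we have $\eta\gtrsim\eps^{-2/3}$. Therefore $\delta_1\delta^{-\sigma}\le\eps^\kappa\delta$, and \eqref{upper} gives the two upper bounds.

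For the lower bound, let $\theta$ be the direction used in \eqref{lower}. Average $l_\theta(e_\theta\cdot\nabla Y_f)$ over the two-dimensional tori orthogonal to $\theta$. Only the waves $\pm\theta$ survive, and $l_\theta r_\theta=1$ while $l_\theta r_{-\theta}=0$. By \eqref{rep}, the average is $\eta^{-\beta}\pa_zu_\theta+O(\eps^\kappa\delta)$. Since $1-s\ge\eps^\kappa$, \eqref{lower} gives
\[
\|\nabla Y_f\|_{L^\infty}\gtrsim\frac{\nu\delta}{1-s}.
\]
Undoing the normalization changes these estimates only by bounded factors.
\end{proof}

\begin{proof}[Proof of the last claim of Theorem \ref{thmF}]
Normalize the solution at $\eta=1$ and put $\eps=\|Y(1)\|_{L^2}>0$. Then $\bar Y(1)=0$, and \eqref{data} holds if $r$ is small.

The linear system for $(\hat\psi_k,e_k\cdot\hat w_k)$ has trace $-2\beta/\eta$. So $\eta^\beta$ times its propagator has determinant $1$. This matrix is bounded by Lemma \ref{modes}(a), and hence so is its inverse. As $w(1)$ is a gradient, we obtain
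\[
|\hat Y_k(1)|\lesssim|a^{\rm lin}_k|+|a^{\rm lin}_{-k}| .
\]
The function $\pa_zu_\theta^{\rm lin}$ has mean zero and is at least $-\Theta$, so $|k||a^{\rm lin}_k|\le2\Theta$. Since $\|Y(1)\|_{H^N}\le1$, at least half of $\|Y(1)\|_{L^2}^2$ lies in the frequencies $|k|\le R:=C\eps^{-1/N}$. Thus
\[
\eps^2\lesssim\Theta^2\sum_{0<|k|\le R}|k|^{-2}\lesssim\Theta^2\eps^{-1/N}.
\]
For large $N$ and small $r$ this gives $\Theta\ge\eps^{1+\kappa}$. By part (i), $\|\nabla Y\|_{H^{N-1}}$ reaches $\delta^{-1}\ge\eps^{-1}$.
\end{proof}

\section{Proof of Theorem \ref{thmS}}\label{sec:S}

Every time is now admissible. If the solution does not break, Lemma \ref{decay} shows that $T_*=\infty$. By \eqref{low}, the normalizations at two times $T<T'$ differ by $O(\delta(T))$. So they converge as $T\to\infty$, and \eqref{low} holds for the limit on $[1,\infty)$. In this normalization $Y\to0$, which proves the convergence to a constant state. The proofs of Lemma \ref{nonac} and Proposition \ref{burgers} then apply on $[1,\infty)$.

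By \eqref{B}, there is a constant $C$ such that
\[
|\pa_zf_\theta|\le\tfrac12(1-K)\eta^{-\beta}\zeta_0^2,\qquad\text{where }\zeta_0(\eta)=C\big(\eps\delta^{1-\sigma}\big)^{1/2}.
\]
The function $\zeta_0$ is decreasing. Suppose that $\zeta>\zeta_0$ at some point of some characteristic. By \eqref{ric}, $\zeta$ then increases, stays above $\zeta_0$, and satisfies
\[
\zeta'\ge\tfrac12(1-K)\eta^{-\beta}\zeta^2 .
\]
Since $\ft(\eta)\to\infty$, it becomes infinite in finite time. This is impossible, because $u_\theta$ is smooth.

Hence $-\pa_zu_\theta\le\zeta_0$ everywhere, and so $|k||b_{\bk}|\le2\zeta_0$. Therefore
\[
\sum_{\bk}|b_{\bk}|^2\lesssim\zeta_0\|b\|_{(0)}=O\big(\eta^{-\beta/2+3\beta\sigma/2}\big).
\]
Inserting this in \eqref{rep} gives $\|Y_f\|_{L^2}=O(\eta^{-6\beta/5})$.\qed

\appendix
\section{ODE theory}

The following comparison lemma is standard; compare \cite[\S1.3]{Hor} and the appendix of \cite{OO}.

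\begin{lem}\label{ode}
Let $\zeta\in C^1([1,T])$ solve $\zeta'=\lambda\zeta^2+f$, where $\lambda>0$ and $\int_1^T|f|\le d$. Put $I(\eta)=\int_1^\eta\lambda$.
\begin{itemize}
\item[(a)] If $\zeta(1)-d\ge\zeta_1>0$, then $\zeta_1I<1$ and $\zeta\ge\zeta_1/(1-\zeta_1I)$ on $[1,T]$.
\item[(b)] If $\max(\zeta(1),0)+d\le\zeta_2$, then $|\zeta|\le(|\zeta(1)|+d)/(1-\zeta_2I)$ wherever $\zeta_2I<1$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The function $y=\zeta_1+\int_1^\eta\lambda\zeta^2$ satisfies $0<y\le\zeta$. Hence $y'\ge\lambda y^2$, so $0<1/y\le1/\zeta_1-I$.

(b) Clearly $\zeta\ge-|\zeta(1)|-d$. The positive part $\zeta_+$ is at most $y=\zeta_+(1)+d+\int_1^\eta\lambda\zeta_+^2$. Since $y'\le\lambda y^2$, we have $y\le y(1)/(1-y(1)I)$, and $y(1)\le\min(\zeta_2,|\zeta(1)|+d)$.
\end{proof}

\end{document}
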